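\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[title]{appendix}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{crl*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Crit}{Crit}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\medskip\noindent\fbox{\strut\ #1\ }\ }

\begin{document}

\title{A recognition principle for ball decompositions and a converse to the Lusternik--Schnirelmann theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
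We prove that the Lusternik--Schnirelmann bound on the number of critical points is sharp up to a universal additive constant. Every closed connected smooth manifold $M$, except possibly an exotic $4$-sphere, carries a smooth function with at most $\cat M+3$ critical points. There is no hypothesis on the fundamental group, and none relating the category to the dimension. We also show that the least number of charts in an atlas of $M$ is $\cat M+1$ or $\cat M+2$, which is best possible. The main tool is a recognition principle for decompositions of a manifold into balls, whose hypotheses involve only single pieces and pairs of pieces.
\end{abstract}

\tableofcontents

\section{Introduction}

Lusternik and Schnirelmann introduced the category of a space in order to count critical points that are allowed to be degenerate \cite{LS34}. Let $M$ be a closed connected smooth $d$-manifold. Write $\Crit M$ for the least number of critical points of a smooth function on $M$, and $C(M)$ for the least number of open subsets homeomorphic to $\R^d$ that cover $M$. The classical estimates are
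\begin{equation}\label{eq:classical}
\cat M+1\ \leq\ C(M)\ \leq\ \Crit M\ \leq\ d+1,
\end{equation}
the last one being due to Takens; see \cite{Tak68} and \cite[Chapters 3 and 7]{CLOT}.

For nondegenerate critical points, Smale proved a converse to the Morse inequalities: they are sharp on simply connected manifolds of dimension at least six \cite{Sma62}. The corresponding problem for degenerate critical points has been studied since \cite{Tak68}. Does a manifold of small category always carry a function with few critical points, or can the first three terms of \eqref{eq:classical} be arbitrarily far apart? The known upper bounds either grow with the dimension, or require the category to be large in terms of the dimension, or replace $M$ by its product with a large disk.

We show that the differences are universally bounded.

\begin{thm}\label{thm:A}
Let $M$ be a closed connected smooth manifold which is not an exotic $4$-sphere. Then
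$$\cat M+1\ \leq\ \Crit M\ \leq\ \cat M+3.$$
\end{thm}

For an exotic $4$-sphere, if there is one, \eqref{eq:classical} gives $\Crit M\leq \cat M+4$. For atlases we obtain the optimal constant.

\begin{thm}\label{thm:B}
Every closed connected smooth manifold $M$ satisfies
$$\cat M+1\ \leq\ C(M)\ \leq\ \cat M+2,$$
and both values occur.
\end{thm}

Since the category is a homotopy invariant, the two theorems have the following consequence.

\begin{crl*}
If $M$ and $N$ are homotopy equivalent closed connected smooth manifolds, then $|C(M)-C(N)|\leq 1$. If neither is an exotic $4$-sphere, then also $|\Crit M-\Crit N|\leq 2$.
\end{crl*}

Our strategy has a parallel in the recognition principle for iterated suspensions of Flynn-Connolly, Moreno-Fern\'andez and Wierstra \cite{FMW}. Their key observation is that a system of cooperations with values in wedges is determined by its arity one part, and that its only relations lie in arity two \cite[Lemma 2.5 and Proposition 2.18]{FMW}. They can therefore deform a coalgebra to an actual suspension by changing unary data and checking a condition on pairs. A decomposition of $M$ into pieces $P_i$ also gives a pinch map to a wedge, $M\to\bigvee_i P_i/\partial P_i$, and we want to deform it until each piece is a ball. It turns out that this too can be done from information in arities one and two.

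To state this, colour the vertices of a triangulation of $M$. The \emph{class} of a colour is the subcomplex spanned by its vertices, and its \emph{piece} is the union of the cells dual to these vertices. The pieces cover $M$ and have disjoint interiors.

\begin{thm}\label{thm:C}
Let $M$ be a closed connected PL manifold of dimension $d\geq 6$, and let $n\geq1$ satisfy $2n+2\leq d$. Suppose that a triangulation of $M$ has a colouring such that:
\begin{enumerate}
\item[\rm(R1)] every class has dimension at most $n-1$ and is null-homotopic in $M$;
\item[\rm(R2)] every simplex with at most two colours has dimension at most $d-n-1$.
\end{enumerate}
Then some subdivision has a colouring, by the same colours, all of whose pieces are PL balls.
\end{thm}

The proof cones off each piece inside the walls that separate the other pieces. A cone placed in these walls does not change the other pieces, and (R2) provides enough room to place it there. A decomposition into balls then yields a function with one critical point for each ball. The second ingredient of Theorem \ref{thm:A} is that two extra colours suffice to turn a categorical cover into a colouring whose classes have dimension about $d/3$.

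\medskip

We now compare these results with earlier work. Takens \cite{Tak68} showed how to pass from a filling by smooth balls to a function, and improved the bound $d+1$ for highly connected manifolds. Sadykov and Trunov \cite{ST} study the reverse passage, from functions to fillings. The closest predecessor of Theorem \ref{thm:B} is the theorem of Singhof \cite{Sin79} that $C(M)=\cat M+1$ when $M$ is $c$-connected and its category is at least about $d/(2c+2)$. For smaller category, his upper bound is of that same order and so grows with $d$. The closest predecessor of Theorem \ref{thm:A} is due to Cornea \cite{Cor98}. For $2$-connected $M$ and large $N$, he constructs a function on $M\times D^N$, regular and maximal on the boundary, with at most $\cat M+2$ critical points. We know of no earlier bound for $\Crit M-\cat M$ or $C(M)-\cat M$ that is valid for all closed manifolds and independent of the dimension.

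Several of our tools have a history. Adding two colourings is the device behind the product inequality for category \cite{Fox41}, and covers of different kinds are combined in a similar way by Dranishnikov \cite{Dra10} and by Oprea and Strom \cite{OS11}. Lowering the dimension of categorical sets in order to engulf them is the method of \cite{Sin79}. Coning off categorical sets is the standard way of comparing category with strong category \cite[Chapter 3]{CLOT}. Decompositions of a manifold into pieces with low-dimensional spines are studied by Rubinstein and Tillmann \cite{RT20}, who obtain them from vertex colourings, and by Sadykov \cite{Sad26}.

Two remarks close this introduction. From \cite{FMW} we take the viewpoint of supports mentioned in Section \ref{sec:cover}, and our proofs do not depend on the theorems of that paper. Also, we do not determine the optimal constant in Theorem \ref{thm:A}. It cannot be lowered to $1$, by Theorem \ref{thm:B} and \eqref{eq:classical}, but we do not know whether some manifold has $\Crit M=\cat M+3$.

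\subsection*{Notation and conventions}

A subspace is \emph{null-homotopic} in $M$ if its inclusion is homotopic to a constant map. The category is normalized: $\cat M\leq k$ means that $M$ is covered by $k+1$ null-homotopic open sets. A closed manifold of category $1$ is a homotopy sphere. An \emph{exotic $4$-sphere} is a smooth homotopy $4$-sphere that is not diffeomorphic to $S^4$.

Throughout, $M$ is closed, connected and of dimension $d\geq1$. Triangulations of smooth manifolds are smooth triangulations in the sense of Whitehead \cite{Whi40}. They are PL manifolds, each closed simplex is smoothly embedded, and their subdivisions are again smooth triangulations. We denote by $K'$ the barycentric subdivision of $K$ and by $\hat\sigma$ the barycentre of $\sigma$. The simplices of $K'$ correspond to the chains of simplices of $K$.

We use the theory of collapses and regular neighbourhoods as in \cite[Chapter 3]{RS72}. In particular, regular neighbourhoods in $M$ are unique up to ambient isotopy, and if $X$ collapses to $Y$, then a regular neighbourhood of $X$ is also one of $Y$. We also use two forms of general position \cite[Chapter 5]{RS72}, \cite[Chapter 6]{Zee63}. In both, $(A,A_0)$ is a compact polyhedral pair.
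\begin{enumerate}
\item[(GP1)] Let $L\subseteq M$ be a compact polyhedron with $\dim A+\dim L<d$. A map $A\to M$ sending $A_0$ into $M\setminus L$ can be moved into $M\setminus L$ by an arbitrarily small homotopy relative to $A_0$.
\item[(GP2)] Let $Q$ be a PL manifold with $2\dim A<\dim Q$. A map $A\to Q$ that restricts to a PL embedding $A_0\to\partial Q$ is homotopic, relative to $A_0$, to a PL embedding sending $A\setminus A_0$ into $Q\setminus\partial Q$.
\end{enumerate}

\medskip
\noindent\textbf{MSC 2020:} 55M30, 57R70, 58E05, 57Q65.

\noindent\textbf{Key words and phrases:} Lusternik--Schnirelmann category, Critical points, Minimal atlases, Recognition principle.

\section{Colourings of triangulated manifolds}

This section sets up the decompositions that we will deform. Section \ref{sec:pieces} describes the pieces of a colouring and their intersections. In Section \ref{sec:cover} we build a colouring with small classes out of a categorical cover, and in Section \ref{sec:atlas} we deduce Theorem \ref{thm:B}.

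\subsection{Classes, pieces and walls}\label{sec:pieces}

\begin{definition}
A \emph{colouring} of a triangulation $K$ of $M$ is a function $\chi$ from the vertices of $K$ to the integers. Its values are the \emph{colours}, and $\chi(\sigma)$ denotes the set of colours of the vertices of a simplex $\sigma$. For a colour $i$:
\begin{itemize}
\item the \emph{class} $K_i$ is the full subcomplex of $K$ on the vertices of colour $i$;
\item the \emph{piece} $P_i$ is the full subcomplex of $K'$ on the vertices $\hat\sigma$ with $i\in\chi(\sigma)$.
\end{itemize}
For a nonempty set $S$ of colours, put $P_S=\bigcap_{i\in S}P_i$. The \emph{walls} are the $P_S$ with $|S|=2$, and $W$ denotes their union.
\end{definition}

The pieces cover $M$, because a chain $\sigma_0<\dots<\sigma_p$ spans a simplex of $P_i$ for each $i\in\chi(\sigma_0)$. The piece $P_i$ is the derived neighbourhood of the full subcomplex $K_i$. It is therefore a regular neighbourhood of $K_i$, and collapses to it.

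A colouring is a simplicial map from $K$ to a simplex, and the $P_S$ are the dual cells of this map. We can thus apply a theorem of Cohen \cite[Section 5]{Coh67}.

\begin{lemma}[Cohen]\label{lem:cohen}
Each $P_S$ is empty or a compact PL manifold of dimension $d+1-|S|$, and its boundary is $\bigcup_{T\supsetneq S}P_T$. In particular, $\partial P_i=P_i\cap W$.
\end{lemma}

\subsection{The colouring associated to a categorical cover}\label{sec:cover}

The next result says that $r-1$ extra colours divide the dimension of the classes by $r$.

\begin{proposition}\label{prop:colouring}
Let $k=\cat M$. Divide $\{0,1,\dots,d-k\}$ into nonempty consecutive intervals $E_0<\dots<E_{r-1}$, and let $n$ be the largest of their cardinalities. Then there is a triangulation $T$ of $M$, and there are functions $g$ and $h$ on its simplices with values in $\{0,\dots,k\}$ and $\{0,\dots,r-1\}$ respectively, such that the colouring
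$$\chi(\hat\sigma)=g(\sigma)+h(\sigma)$$
of $T'$ has the following properties.
\begin{enumerate}
\item For every simplex $\sigma$ of $T$, we have $\dim\sigma-g(\sigma)\in E_{h(\sigma)}$.
\item The functions $g$ and $h$ are constant on every chain that spans a monochromatic simplex.
\item There are at most $k+r$ colours. Every class has dimension at most $n-1$ and is null-homotopic in $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_0,\dots,U_k$ be a cover by null-homotopic open sets. Choose $T$ so fine that each closed simplex lies in one of them, and define
$$g_0(\sigma)=\min\{i\mid\sigma\subseteq U_i\},\qquad
g(\sigma)=\max\big\{\dim\sigma-(d-k),\ \min\{g_0(\sigma),\dim\sigma\}\big\}.$$
Both functions take values in $\{0,\dots,k\}$ and are non-decreasing for the face relation. The number $e(\sigma)=\dim\sigma-g(\sigma)$ lies between $0$ and $d-k$. Define $h(\sigma)$ by the condition $e(\sigma)\in E_{h(\sigma)}$. This gives item 1.

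\step{Item 2}
Let $\sigma$ be a proper face of $\tau$ with $\chi(\hat\sigma)=\chi(\hat\tau)$, and put
$$\delta=g(\tau)-g(\sigma)=h(\sigma)-h(\tau)\geq0.$$
Suppose $\delta>0$. The intervals are nonempty and ordered, so $e(\sigma)-e(\tau)\geq\delta$. But
$$e(\sigma)-e(\tau)=\delta-(\dim\tau-\dim\sigma)<\delta.$$
Hence $\delta=0$.

\step{Item 3}
The colours lie between $0$ and $k+r-1$. By items 1 and 2, the simplices of a monochromatic chain have distinct dimensions in a translate of a single interval. So there are at most $n$ of them.

Let $\sigma$ be a proper face of $\tau$ with $g(\sigma)=g(\tau)=i$. We claim that $g_0(\sigma)=g_0(\tau)=i$. Indeed,
$$i\leq\dim\sigma<\dim\tau\leq i+d-k.$$
Since $\min\{g_0(\tau),\dim\tau\}\leq i$ and $\dim\tau>i$, we get $g_0(\tau)\leq i$. Since $\dim\sigma-(d-k)<i$, we must have $\min\{g_0(\sigma),\dim\sigma\}=i$, so $g_0(\sigma)\geq i$. The claim follows because $g_0$ is non-decreasing.

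Consequently, each connected component of a class is either a point or is contained in one of the $U_i$. As $M$ is path connected, the whole class is null-homotopic.
\end{proof}

\begin{remark}
The sum $g+h$ can be described in terms of supports. Suppose the colours lie in $\{0,\dots,m\}$, and let $\varphi_i(x)$ be the sum of the barycentric coordinates of $x$ at the vertices of colour $i$. Call the multiset $\{\varphi_0(x)+\dots+\varphi_{i-1}(x)\}_{1\leq i\leq m}$ in $[0,1]$ the support of $x$. For $m=1$, collapsing each of the two classes to a point turns $M$ into a suspension, and the support is the suspension coordinate, as is the cubical support of \cite[Section 3.1]{FMW}. A vertex of colour $j$ has $j$ support points at $0$ and the others at $1$. On vertices, adding two colourings thus amounts to taking the union of their supports.
\end{remark}

\subsection{Minimal atlases}\label{sec:atlas}

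We use the following case of Zeeman's engulfing theorem \cite[Chapter 7]{Zee63}: a compact null-homotopic polyhedron $X\subseteq M$ with $\dim X\leq d-3$ and $2\dim X\leq d-2$ lies in the interior of a PL $d$-ball.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $k=\cat M$. If $k=1$, then $M$ is homeomorphic to a sphere by the topological Poincar\'e conjecture, and $C(M)=2$. If $k=d$, use \eqref{eq:classical}. Otherwise $2\leq k<d$, and we apply Proposition \ref{prop:colouring} with $r=2$ and
$$n=\left\lceil\frac{d-k+1}{2}\right\rceil\leq\frac d2.$$
Each class satisfies $2\dim K_i\leq d-2$. Since $d\geq3$, it also satisfies $\dim K_i\leq d-3$. So $K_i$ lies in the interior of a ball, and so does a small regular neighbourhood of it. By uniqueness of regular neighbourhoods, $P_i$ lies in the interior of a ball. There are at most $k+2$ pieces, so $C(M)\leq k+2$.

Spheres attain the lower value. For the upper value, we recall why
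\begin{equation}\label{eq:puncture}
C(M)\geq\cat(M\setminus\{x\})+2.
\end{equation}
Take a minimal cover $V_0,\dots,V_m$ by copies of $\R^d$, and closed round balls $B_i\subseteq V_i$ whose interiors still cover $M$. By minimality, some point $x$ lies outside $B_1\cup\dots\cup B_m$, and hence in the interior of $B_0$. The space $M\setminus\{x\}$ deformation retracts to $M\setminus\operatorname{int}B_0$. The latter is covered by the interiors of $B_1,\dots,B_m$, which are contractible subsets of $M\setminus\{x\}$. Their preimages under the retraction form a cover of $M\setminus\{x\}$ by $m$ null-homotopic open sets, which proves \eqref{eq:puncture}.

Iwase \cite{Iwa02,Iwa03} and Lambrechts, Stanley and Vandembroucq \cite{LSV02} constructed closed connected smooth manifolds with $\cat(M\setminus\{x\})=\cat M$. These have $C(M)=\cat M+2$.
\end{proof}

\section{The Recognition Principle for ball decompositions}

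In this section we prove Theorem \ref{thm:C}. The balls found in Section \ref{sec:atlas} overlap, and now we need them to have disjoint interiors. Fix $M$, $n$ and a coloured triangulation $K$ as in the theorem. The heart of the proof is the following statement.

\begin{proposition}\label{prop:cones}
There are pairwise disjoint compact polyhedra $C_j\subseteq W$, one for each colour, such that $C_j$ is PL homeomorphic to the cone on $K_j$, its base is $X_j=C_j\cap P_j$, and the inclusion $X_j\hookrightarrow P_j$ is a homotopy equivalence.
\end{proposition}

Since $W$ is not a manifold, we first need a suitable form of general position, which is given in Section \ref{sec:gp}. We construct the cones in Section \ref{sec:cones}. In Section \ref{sec:recolour} we give the cone $C_j$ the colour $j$, and check that the new pieces are balls.

\subsection{Embeddings compatible with the pieces}\label{sec:gp}

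Let $A$ be a compact polyhedron covered by compact subpolyhedra $A_i$, one for each colour. Put $A_S=\bigcap_{i\in S}A_i$ and $\dot A_S=\bigcup_{T\supsetneq S}A_T$. We call a map $f:A\to M$ \emph{compatible} if $f(A_i)\subseteq P_i$ for all $i$. These unary conditions imply that $f(A_S)\subseteq P_S$ and $f(\dot A_S)\subseteq\partial P_S$ for all $S$.

\begin{lemma}\label{lem:gp}
Suppose that $2\dim A_S\leq d-|S|$ whenever $A_S$ is nonempty. Then every compatible map is homotopic, through compatible maps, to a PL embedding $\iota$ with $\iota^{-1}(P_i)=A_i$ for all $i$.
\end{lemma}

\begin{proof}
We go through the nonempty sets $S$ of colours in order of non-increasing cardinality, and arrange that
\begin{equation}\label{eq:stage}
f|_{A_S}\text{ is a PL embedding that sends }A_S\setminus\dot A_S\text{ into }P_S\setminus\partial P_S.
\end{equation}
By Lemma \ref{lem:cohen}, the set $P_T\setminus\partial P_T$ consists of the points that lie in $P_i$ exactly for $i\in T$. In particular these sets are pairwise disjoint. So, once \eqref{eq:stage} holds for all $T\supsetneq S$, the map $f$ is a PL embedding of $\dot A_S$ in $\partial P_S$. As $2\dim A_S<\dim P_S$, (GP2) gives a homotopy of $f|_{A_S}$ in $P_S$, relative to $\dot A_S$, after which \eqref{eq:stage} holds.

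It remains to extend this homotopy to $A$. If $T\neq S$ and $|T|\geq|S|$, then $A_T\cap A_S=A_{S\cup T}\subseteq\dot A_S$, and we take the constant homotopy on $A_T$. Thus the earlier stages are preserved. We treat the remaining sets $T$ in order of non-increasing cardinality. When we reach $T$, the part of $A_T$ on which the homotopy is already defined is $\dot A_T$, and there it takes values in $P_T$. The homotopy extension property extends it to a homotopy of $f|_{A_T}$ in $P_T$.

At the end, \eqref{eq:stage} holds for all $S$, and this is the assertion of the lemma.
\end{proof}

\subsection{Cones inside the walls}\label{sec:cones}

\begin{proof}[Proof of Proposition \ref{prop:cones}]
Fix a colour $j$. Let $A$ be the cone on $K_j$ and let $B=K_j$ be its base, so that $\dim A\leq n$ and $\dim B\leq n-1$. We call a map $A\to M$ a \emph{contraction} if it sends $B$ into $P_j$, and the resulting map $B\to P_j$ is homotopic to the inclusion of $K_j$.

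\step{Step 1}
\emph{There is a contraction with values in the walls between the other pieces.}

Let $L_j$ be the subcomplex of $K$ formed by the simplices with at most one colour different from $j$. By (R2), we have $\dim L_j+n<d$. Let $W_j$ be the full subcomplex of $K'$ on the barycentres of the remaining simplices, namely those with at least two colours different from $j$.

The full subcomplexes $L_j'$ and $W_j$ of $K'$ have complementary sets of vertices. Hence there is a deformation retraction
$$\rho:M\setminus L_j\longrightarrow W_j,$$
given by setting the barycentric coordinates at the vertices of $L_j'$ equal to zero and rescaling the others. During the deformation, each point stays in every closed simplex of $K'$ that contains it. In particular, the points of $P_j\setminus L_j$ stay in $P_j$.

The class $K_j$ lies in the interior of $P_j$. By (GP1), its inclusion is homotopic in $P_j$ to a map $B\to P_j\setminus L_j$. By (R1), this map extends to $A\to M$. By (GP1) again, the extension can be chosen to miss $L_j$. Composing with $\rho$ gives a contraction $f:A\to W_j$.

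By simplicial approximation, we may assume that $f$ is simplicial for a triangulation of $A$ in which $B$ is a subcomplex. It is still a contraction, since $P_j\cap W_j$ is a subcomplex of $W_j$.

\step{Step 2}
\emph{There is a contraction that satisfies the hypotheses of Lemma \ref{lem:gp}.}

For a vertex $v$ of $A$, write $f(v)=\hat\sigma_v$, and choose a pair of colours
$$c(v)\subseteq\chi(\sigma_v)\setminus\{j\},\qquad |c(v)|=2.$$
These pairs are all that we record about the position of $f$ among the pieces. For $i\neq j$, let $A_i$ be the full subcomplex of $A'$ on the barycentres of the simplices that have a vertex $v$ with $i\in c(v)$. Let $A_j=B'$, which is also full in $A'$. If $\alpha_0<\dots<\alpha_p$ is a chain in $A$ and $v$ is a vertex of $\alpha_0$, then the chain spans a simplex of $A_i$ for both $i\in c(v)$. Therefore,
\begin{equation}\label{eq:twice}
\text{every point of $A$ lies in at least two of the $A_i$.}
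\end{equation}

For a simplex $\alpha$ of $A$, the simplices $\sigma_v$ with $v\in\alpha$ form a chain in $K$. Let $\sigma_\alpha$ be the largest of them. The rule $\hat\alpha\mapsto\hat\sigma_\alpha$ defines a simplicial map $f':A'\to K'$. It sends each $\alpha$ into the simplex $f(\alpha)$, so the linear homotopy from $f$ to $f'$ shows that $f'$ is a contraction. The set $\chi(\sigma_\alpha)$ contains $c(v)$ for every $v\in\alpha$, and it contains $j$ if $\alpha\subseteq B$. Since the pieces are full in $K'$, the map $f'$ is compatible.

We now estimate the dimension of a nonempty $A_S$. Suppose first that $j\notin S$. If $\hat\alpha$ is a vertex of $A_S$, then $S$ is covered by the pairs $c(v)$ with $v\in\alpha$. Thus $|S|/2-1\leq\dim\alpha\leq n$. The dimensions along a chain are distinct, so
$$2\dim A_S\leq 2n+2-|S|.$$
If $j\in S$, the same argument gives $(|S|-1)/2-1\leq\dim\alpha\leq n-1$, and so
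$$2\dim A_S\leq2n+1-|S|.$$
In both cases $2\dim A_S\leq d-|S|$, because $2n+2\leq d$.

\step{Step 3}
\emph{The cones can be embedded simultaneously.}

Perform Steps 1 and 2 for every colour $j$, and take the disjoint union of the cones, of their covers, and of the maps $f'$. The dimension estimates persist, so Lemma \ref{lem:gp} gives a PL embedding of this disjoint union. Let $C_j$ be the image of the $j$-th cone.

The $C_j$ are pairwise disjoint, and they lie in $W$ by \eqref{eq:twice}. The part of the $j$-th cone that is mapped to $P_j$ is exactly its base. The base stays in $P_j$ throughout the homotopy, so the embedding of the $j$-th cone is still a contraction. Since $K_j\hookrightarrow P_j$ is a homotopy equivalence, so is $X_j\hookrightarrow P_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}\label{sec:recolour}

Choose a subdivision $J$ of $K'$ in which the cones $C_j$ of Proposition \ref{prop:cones} are subcomplexes. Define a colouring of $J'$ by
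$$\widetilde\chi(\hat\tau)=
\begin{cases}
j&\text{if }\tau\subseteq C_j,\\
\min\{i\mid\tau\subseteq P_i\}&\text{if $\tau$ is contained in none of the cones.}
\end{cases}$$
It has the same colours as $\chi$. Let $Y_j$ be its classes. Its pieces are regular neighbourhoods of the $Y_j$, and we must show that these are balls.

\step{Step 1}
\emph{The polyhedron $P_j\cup C_j$ collapses to $Y_j$.}

Every simplex $\tau$ of $J$ with $\widetilde\chi(\hat\tau)=j$ lies in $P_j\cup C_j$. All simplices of $C_j$ receive the colour $j$. So do all simplices of $P_j$ that are not contained in $\partial P_j=P_j\cap W$, since they lie in no cone and in no other piece. Hence $Y_j$ is obtained from the barycentric subdivision of $P_j\cup C_j$ by deleting the open stars of some vertices $\hat\tau$, where $\tau\subseteq\partial P_j$ and $\tau\not\subseteq C_j$.

Delete these vertices in order of non-decreasing $\dim\tau$. When we reach $\hat\tau$, the barycentres of all simplices of $P_j$ that properly contain $\tau$ are still present, and no simplex of $C_j$ contains $\tau$. So the current link of $\hat\tau$ is the join of a subcomplex of $(\partial\tau)'$ with a copy of the subdivided link of $\tau$ in $P_j$. The second factor is a nonempty PL ball, because $\tau\subseteq\partial P_j$. The join is therefore PL homeomorphic to a cone, and is collapsible. A cone on a collapsible polyhedron collapses to its base, so each deletion is a collapse.

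\step{Step 2}
\emph{The polyhedron $P_j\cup C_j$ is contractible, and collapses to a polyhedron of dimension at most $n$.}

It is contractible because it is the mapping cone of the homotopy equivalence $X_j\hookrightarrow P_j$. Triangulate $P_j$ so that $X_j$ is a subcomplex and $P_j$ collapses simplicially to $K_j$. Arrange the elementary collapses in order of non-increasing dimension, and perform only those whose larger simplex has dimension greater than $n$. The result is a complex $Z_j$ of dimension at most $n$. Only simplices of dimension at least $n$ have been removed, so $Z_j$ contains $X_j=P_j\cap C_j$. Hence $P_j\cup C_j$ collapses to $Z_j\cup C_j$, which has dimension at most $n$.

\step{Step 3}
\emph{The new pieces are balls.}

Let $N$ be a regular neighbourhood of $P_j\cup C_j$. By Step 2, it is contractible, and it is a regular neighbourhood of $Z_j\cup C_j$. This polyhedron has codimension at least $d-n\geq n+2\geq3$, so its complement in $N$ is simply connected by general position. That complement deformation retracts to $\partial N$. A compact contractible PL manifold of dimension at least six with simply connected boundary is a ball, by the $h$-cobordism theorem \cite[Chapter 6]{RS72}. Thus $N$ is a PL ball.

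By Step 1, $N$ is also a regular neighbourhood of $Y_j$. By uniqueness, the piece of $\widetilde\chi$ of colour $j$ is a PL ball. \hfill$\square$

\section{The converse to the Lusternik--Schnirelmann theorem}

In this section we deduce Theorem \ref{thm:A}. It is essentially the case $r=3$ of the following more precise result.

\begin{theorem}\label{thm:general}
Let $M$ be a closed connected smooth manifold of dimension $d\geq6$ and category $k$. If $r\geq1$ is an integer with
$$3\left\lceil\frac{d-k+1}{r}\right\rceil\leq d,$$
then $\Crit M\leq k+r$.
\end{theorem}

The passage from balls to functions is a version for triangulations of Takens' theorem on fillings \cite{Tak68}. We state it here and prove it in Appendix \ref{app:smooth}.

\begin{proposition}\label{prop:function}
Let $M$ be a closed connected smooth manifold of dimension $d\geq6$. If a smooth triangulation of $M$ has a colouring with $m+1$ colours all of whose pieces are PL balls, then $\Crit M\leq m+1$.
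\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $n=\lceil(d-k+1)/r\rceil$. If $r>d-k+1$, replacing $r$ by $d-k+1$ does not change $n$, so we may assume $r\leq d-k+1$. Apply Proposition \ref{prop:colouring} with intervals of cardinality at most $n$. The resulting colouring has at most $k+r$ colours and satisfies (R1). A simplex with at most two colours has at most $2n$ vertices, and $2n-1\leq d-n-1$ because $3n\leq d$. This is (R2). Finally, $2n+2\leq 2d/3+2\leq d$ because $d\geq6$. The result follows from Theorem \ref{thm:C} and Proposition \ref{prop:function}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The lower bound is part of \eqref{eq:classical}. Dimensions $d\leq5$ are treated in Appendix \ref{app:low}, so let $d\geq6$ and put $k=\cat M$.

If $k=1$, then $M$ is a homotopy sphere and has a Morse function with two critical points \cite{Sma62}. If $k\geq3$, then
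$$3\left\lceil\frac{d-k+1}{3}\right\rceil\leq d-k+3\leq d,$$
and Theorem \ref{thm:general} applies with $r=3$. It also applies with $r=3$ if $k=2$ and $d\equiv0,1\pmod3$.

There remains the case $k=2$ and $d=3n-1$, with $n\geq3$. Apply Proposition \ref{prop:colouring} with intervals $E_0,E_1,E_2$ of cardinalities $n$, $n-1$, $n-1$. The colouring has at most five colours and satisfies (R1), and $2n+2\leq d$.

To verify (R2), consider a chain with at most two colours. It is a union of at most two chains on which $g$ and $h$ are constant. If $h\neq0$ on one of them, the chain has at most $2n-1$ elements. Otherwise every simplex $\sigma$ in it satisfies $\dim\sigma\leq g(\sigma)+n-1\leq n+1$, and the chain has at most $n+2\leq2n-1$ elements. In either case it spans a simplex of dimension at most $2n-2=d-n-1$. Theorem \ref{thm:C} and Proposition \ref{prop:function} now give $\Crit M\leq5=k+3$.
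\end{proof}

\begin{remark}
For $d\geq6$, the case $r=2$ of Theorem \ref{thm:general} shows that $\Crit M\leq\cat M+2$ whenever $3\cat M\geq d+6$. The case $r=1$ shows that $\Crit M=\cat M+1$ whenever $3\cat M\geq2d+3$. This last range lies within the one studied by Singhof \cite{Sin79}.
\end{remark}

\begin{appendices}

\section{The function associated to a ball decomposition}\label{app:smooth}

This appendix contains the proof of Proposition \ref{prop:function}. The idea of shrinking a critical set to a point comes from \cite{Tak68}, and the last step is a standard construction of smooth Lyapunov functions.

Let $K$ be the triangulation and $\chi$ the colouring. Renumber the colours as $0,\dots,m$, and let $X$ be the union of the classes $K_0,\dots,K_m$, which are disjoint.

\step{Step 1}
\emph{A piecewise smooth function.}

Let $t_u$ denote the barycentric coordinate at a vertex $u$, and put $f=\sum_u\chi(u)t_u$. This function is continuous, and it is smooth on each closed simplex, so it is Lipschitz on $M$. On each simplex, consider the vector field
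$$\dot t_u=(\chi(u)-f)\,t_u.$$
It is tangent to every face, and on a face it restricts to the field given by the same formula. These fields therefore define a continuous vector field $v$ on $M$. On the interior of each $d$-simplex we have $df(v)=\lambda$, where
$$\lambda=\sum_u(\chi(u)-f)^2\,t_u.$$
The function $\lambda$ is continuous on $M$, vanishes on $X$, and is positive on $M\setminus X$.

\step{Step 2}
\emph{Smoothing outside the classes.}

Choose a locally finite smooth partition of unity $\psi_1,\psi_2,\dots$ on $M\setminus X$, with compact supports contained in charts. In such a chart, let $f_\epsilon$ be the convolution of $f$ with a mollifier $\eta_\epsilon$. Then
$$df_\epsilon(v)(x)=\int\Big(\lambda(y)+df_y\big(v(x)-v(y)\big)\Big)\,\eta_\epsilon(x-y)\,dy.$$
Since $df$ is essentially bounded and $v$ is continuous, $df_\epsilon(v)$ tends to $\lambda$ uniformly on compact sets. Also $f_\epsilon$ tends to $f$ uniformly on compact sets. Hence there are smooth functions $f_a$, defined near the support of $\psi_a$, which satisfy on that support
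$$df_a(v)>\lambda/2\qquad\text{and}\qquad|f_a-f|\,\big(1+|d\psi_a(v)|\big)<2^{-a-1}\lambda.$$
Put $F=\sum_a\psi_af_a$. Since $\sum_ad\psi_a=0$, we obtain
$$dF(v)=\sum_a\psi_a\,df_a(v)+\sum_a(f_a-f)\,d\psi_a(v)>0.$$
So $F$ is smooth and has no critical points on $M\setminus X$. As $|F-f|<\lambda$, it extends continuously to $M$, with the value $i$ on $K_i$.

\step{Step 3}
\emph{Shrinking the classes to points.}

The class $K_i$ has arbitrarily small regular neighbourhoods, and they are all PL balls. Their interiors are diffeomorphic to $\R^d$, because $\R^d$ has a unique smooth structure for $d\geq5$ \cite{Sta62}. Therefore $K_i$ is the intersection of a sequence of smooth closed disks $D_1,D_2,\dots$ in the interior of $P_i$, with $D_{p+1}\subseteq\operatorname{int}D_p$.

By the disk theorem \cite{Pal60}, each $D_p\setminus\operatorname{int}D_{p+1}$ is a product cobordism. Thus $D_1\setminus K_i$ is diffeomorphic to $\partial D_1\times[0,\infty)$. The same is true of $D_1\setminus\{x_i\}$ for an interior point $x_i$. We obtain a diffeomorphism $D_1\setminus K_i\to D_1\setminus\{x_i\}$ which is the identity near $\partial D_1$. It preserves compactness of subsets, so it matches deleted neighbourhoods of $K_i$ with deleted neighbourhoods of $x_i$.

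Do this for each $i$ and transport $F$. The result is a continuous function on $M$, again denoted by $F$, such that $F(x_i)=i$, and $F$ is smooth and has no critical points on $M^\circ=M\setminus\{x_0,\dots,x_m\}$.

\step{Step 4}
\emph{Smoothing at the remaining points.}

Given countably many smooth functions or vector fields on $M$, some linear combination of them with positive coefficients converges in the $C^\infty$ topology. Apply this to the products of a gradient of $F$ with the members of a compactly supported partition of unity on $M^\circ$. We obtain a smooth vector field $w$ on $M$ that vanishes at the $x_i$ and satisfies $dF(w)>0$ on $M^\circ$. Let $\Phi_t$ be its flow.

Let $y\in M^\circ$. The function $t\mapsto F(\Phi_t(y))$ is continuous and strictly increasing, so we can fix $t$ such that $F(\Phi_t(y))$ is not an integer. Choose a smooth non-decreasing function $\theta:\R\to\R$ that is constant near each integer and has positive derivative at $F(\Phi_t(y))$. The function
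$$G_y=\theta\circ F\circ\Phi_t$$
is constant near each $x_i$, and is therefore smooth on all of $M$. Since $\Phi_t$ preserves $w$, we have $dG_y(w)\geq0$ everywhere, with strict inequality at $y$.

Countably many of the open sets $\{dG_y(w)>0\}$ cover $M^\circ$. Let $G$ be a $C^\infty$-convergent combination of the corresponding functions $G_y$, with positive coefficients. Then $dG(w)>0$ on $M^\circ$, so $G$ has at most $m+1$ critical points. \hfill$\square$

\section{Manifolds of dimension at most five}\label{app:low}

Here we prove Theorem \ref{thm:A} for $d\leq5$, where it follows from known results. Let $k=\cat M$. If $d\leq k+2$, the bound $\Crit M\leq d+1$ of \eqref{eq:classical} suffices. If $k=1$ and $d\in\{4,5\}$, then $M$ is diffeomorphic to a sphere, by hypothesis for $d=4$ and by \cite[Section 9]{Mil65} for $d=5$.

The only other case is $d=5$ and $k=2$. We use three facts.
\begin{enumerate}
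\item A closed connected manifold of dimension at least three and category two has free fundamental group \cite{DKR08}.
\item If $V$ is a compact $d$-dimensional cobordism and $(V,\partial_-V)$ is $q$-connected, with $q\leq d-4$, then $V$ has a handle decomposition on $\partial_-V$ without handles of index at most $q$ \cite{Wal71}.
\item Finitely many nondegenerate critical points on a connected level set can be replaced by a single critical point, by changing the function only near that level. This is the construction behind Takens' bound $d+1$; see \cite{Tak68} and \cite[Chapter 7]{CLOT}.
\end{enumerate}
By the first fact, there is a handlebody $N\subseteq M$, made of one $0$-handle and some $1$-handles, such that $\pi_1N\to\pi_1M$ is an isomorphism. Let $V$ be the closure of its complement. By general position, $\pi_1\partial N\to\pi_1V$ is an isomorphism. By the second fact, $V$ is built on $\partial N$ with handles of index at least two. After cancellation we may assume that there is only one $5$-handle.

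The attaching circles of the $2$-handles are null-homotopic in $V$, and hence in the $4$-manifold $\partial N$. Homotopic links of circles in a $4$-manifold are isotopic, so these circles can be moved off the $1$-handles. The handles of indices one and two can then be attached simultaneously. This gives a Morse function with at most five critical values, corresponding to the sets of indices $\{0\}$, $\{1,2\}$, $\{3\}$, $\{4\}$ and $\{5\}$. Its level sets are connected, because it has one minimum and one maximum, and the $1$-handles lie below the $4$-handles. The third fact gives $\Crit M\leq5=k+3$. \hfill$\square$

\end{appendices}

\end{document}
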